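\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rn}{{\mathbb R}^n}
\newcommand{\comega}{\overline\Omega}
\newcommand{\ang}[1]{\langle {#1}\rangle}
\newcommand{\ol}{\overline}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\CC}{\mathcal C}

\begin{document}

\title[Uniqueness for higher-order fractional Laplacians]
{Uniqueness of positive solutions for higher-order fractional Laplacians and perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a\ge1$ be real, and let $p>1$ be subcritical. We show that the equation $Pu=u^p$ has exactly one positive solution when $P$ is $(-\Delta)^a$ with the restricted Dirichlet condition on a ball. It has exactly one positive finite-energy solution, up to translation, when $P$ is $(c-\Delta)^a$ on $\rn$ ($c>0$) or a product of such operators. For $1\le a\le2$ we also obtain uniqueness in the Brezis--Nirenberg problem $(-\Delta)^au=\lambda u+u^p$ on a ball, the critical exponent included. All these solutions are nondegenerate.

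The results hold in every dimension, with no assumption on the energy level or the Morse index, and they extend to the systems $Pu=v^q$, $Pv=u^p$ with $p,q\ge1$, $pq>1$. The proof combines the exact Green's formula for $(-\Delta)^a$ with the fact, shown here, that $P^{-1}$ preserves the class of radial functions with at most one change of sign.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The fractional Laplacian $(-\Delta)^a$, $a>0$, is the operator on $\rn$ with symbol $|\xi|^{2a}$. Its restricted Dirichlet problem on a smooth bounded set $\Omega$ asks for a function $u$, supported in $\comega$, for which $(-\Delta)^au$ is prescribed in $\Omega$. The solutions behave like $d^a$ at the boundary, where $d=\operatorname{dist}(x,\partial\Omega)$, and their derivatives like $d^{a-1}$. For functions of the latter kind, Grubb \cite{G15,G18} studied the traces
\[
\gamma_0^{a-1}u=\Gamma(a)(u/d^{a-1})|_{\partial\Omega},\qquad
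\gamma_1^{a-1}u=\Gamma(a+1)\partial_\nu(u/d^{a-1})|_{\partial\Omega},
\]
with $\nu$ the interior normal. In \cite{G20}, Th.\ 5.1, she proved for all $a>0$ the exact Green's formula
\begin{equation}\label{green}
((-\Delta)^au,v)_\Omega-(u,(-\Delta)^av)_\Omega
=(\gamma_1^{a-1}u,\gamma_0^{a-1}v)_{\partial\Omega}-(\gamma_0^{a-1}u,\gamma_1^{a-1}v)_{\partial\Omega}.
\end{equation}
It contains the Pohozaev identities of Ros-Oton and Serra \cite{RS14,RS15} for smooth data.

A principal motivation for such formulas is the question of uniqueness for nonlinear problems
\begin{equation}\label{scalar}
Pu=u^p\text{ and }u>0\text{ in }\Omega,\qquad \supp u\subset\comega .
\end{equation}
For second-order operators the answer is classical. It is due to Gidas, Ni and Nirenberg \cite{GNN79} for $-\Delta$ on a ball, to Kwong \cite{K89} for $1-\Delta$ on $\rn$, and to Kwong and Li \cite{KL92}, Zhang \cite{Z92} and Srikanth \cite{S93} for $-\Delta-\lambda$ on a ball. For $0<a<1$, uniqueness of ground states was shown by Frank, Lenzmann and Silvestre \cite{FL13,FLS16} on $\rn$, and by Fall and Weth \cite{FW24} on the ball. Recent results on arbitrary positive solutions in that range include \cite{JZZ26,DIS26}.

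Much less is known for $a>1$, where the maximum principle fails and the nodal arguments of \cite{FLS16,FW24} do not apply. When $a$ is an integer, uniqueness for $(-\Delta)^a$ on a ball follows from the shooting and scaling argument of Dalmasso \cite{D99} together with the symmetry theorem of Berchio, Gazzola and Weth \cite{BGW08}. That argument needs a differential operator, and it needs scale invariance. For $(1-\Delta)^a$ on $\rn$, radial symmetry was proved by Ma and Chen \cite{MC08}. For the fourth-order Schr\"odinger equation with mixed dispersion there are uniqueness results in dimension one and in perturbative regimes; see Amick and Toland \cite{AT92}, and \cite{BCSN18}.

\medskip
Here we answer the uniqueness question, for every $n\ge1$, in the following cases, where $B$ is the open unit ball:
\begin{itemize}
\item[(A)] $\Omega=\rn$ and $P=\prod_{j=1}^J(c_j-\Delta)^{a_j}$, with $c_j>0$ and real $a_j\ge1$. We put $a=\sum_ja_j$.
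\item[(B)] $\Omega=B$ and $P=(-\Delta)^a$, with real $a\ge1$.
\item[(C)] $\Omega=B$ and $P=(-\Delta)^a-\lambda$, with $1\le a\le2$ and $0<\lambda<\lambda_1$. Here $\lambda_1$ is the first Dirichlet eigenvalue of $(-\Delta)^a$.
\end{itemize}
\emph{When $p>1$ and $(n-2a)p<n+2a$, problem \eqref{scalar} has exactly one solution of finite energy, up to translation in case {\rm(A)}. In case {\rm(C)} it has at most one bounded solution also when $(n-2a)p=n+2a$. The solution is nondegenerate} (Corollary \ref{corscalar}).

Case (A) extends Kwong's theorem to all real orders $2a\ge2$, and shows that the extremal of the subcritical Sobolev embedding $H^a(\rn)\subset L_{p+1}(\rn)$ is unique up to translations and multiples (Corollary \ref{corsob}). It includes the mixed dispersion equation
\[
\Delta^2u-\beta\Delta u+\alpha u=u^p\text{ on }\rn,\qquad \alpha>0,\quad\beta\ge2\sqrt\alpha .
\]
Case (C) includes the biharmonic Brezis--Nirenberg problem (cf.\ \cite{PS90,GGS10})
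\[
\Delta^2u=\lambda u+u^{(n+4)/(n-4)}\text{ in }B,\qquad u=\partial_\nu u=0\text{ on }\partial B,\qquad n\ge5.
\]

We in fact prove the results for the system
\begin{equation}\label{system}
Pu_1=u_2^{p_2},\quad Pu_2=u_1^{p_1}\text{ in }\Omega,\qquad\supp u_i\subset\comega,
\end{equation}
with $p_1,p_2\ge1$, $p_1p_2>1$ (Theorems \ref{thmuniq} and \ref{thmnondeg}). For $-\Delta$ on a ball, uniqueness for \eqref{system} is known \cite{D00}. For $1-\Delta$ on $\rn$, symmetry was proved by Busca and Sirakov \cite{BS00}; see also the survey \cite{BST14}. As far as we know, uniqueness for general exponents is new even for this second-order system, as it is for \eqref{scalar} in cases (A) and (C) with $a>1$, and in case (B) with noninteger $a$.

The proof has three steps. We first show that $P^{-1}$ is totally positive of order two on radial functions. Hence, for any solution $u$, the weighted linearized problem has a second radial eigenfunction $w$ with $w/u$ monotone. Next we apply Green's formula to $w$ and $x\cdot\nabla u$. The monotonicity determines the sign of every term, and it follows that \emph{every} solution is an attracting fixed point of the normalized iteration $u\mapsto P^{-1}u^p$. Finally, the iteration acts on a connected set, which cannot be divided into several open basins of attraction.

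Several of the ingredients have a history. The monotonicity of $w/u$ for totally positive kernels goes back to Gantmacher and Krein, cf.\ Karlin \cite{K68}, and Albert \cite{A92} used total positivity of Fourier transforms for solitary waves on the line. Testing a second eigenfunction against $x\cdot\nabla u$ is central in \cite{K89,FL13,FLS16,FW24}, and the use of a Pohozaev identity to control the term $\lambda u$ is modelled on the second-order case \cite{KL92,S93}. The iteration is the power method of Boyd \cite{B74}, which was combined with total positivity by Buslaev and Tikhomirov \cite{BT90}.

\medskip
\noindent\emph{Plan of the paper:} Section \ref{sec2} fixes the notation and describes the kernel of $P^{-1}$. In Section \ref{sec3} we prove the total positivity. In Section \ref{sec4} we derive the eigenvalue estimate from Green's formula, and Section \ref{sec5} contains the uniqueness and nondegeneracy theorems. The Appendix supplies the boundedness, decay and symmetry of solutions, by known methods.

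\section{Notation and preliminaries, the Green kernels}\label{sec2}

All functions are real, and $(\cdot,\cdot)$ is the pairing of $L_2(\Omega)$. A radial function is identified with its profile, and monotonicity refers to $r=|x|$. We write $\ang x=(1+|x|^2)^{1/2}$, and $t_+^\mu$ for the function equal to $t^\mu$ for $t>0$ and to $0$ otherwise. As in \cite{G15},
\[
\dot H^a(\comega)=\{v\in H^a(\rn)\mid\supp v\subset\comega\},\qquad
\mathcal E_\mu(\ol B)=(1-|x|^2)_+^\mu\, C^\infty(\ol B).
\]
Formula \eqref{green} will only be used for functions in $\mathcal E_{a-1}(\ol B)$.

From now on $P$ is as in (A), (B) or (C), and we set $\lambda=0$ in the first two cases. The quadratic form of $P$ is coercive on $\dot H^a(\comega)$. The corresponding solution operator $K\colon L_2(\Omega)\to\dot H^a(\comega)$ is injective and symmetric.

In case (A) we use that $(c-\Delta)^{-a}=\Gamma(a)^{-1}\int_0^\infty t^{a-1}e^{-ct}e^{t\Delta}\,dt$. It gives $K=\int_0^\infty\varphi(t)e^{t\Delta}\,dt$ with $0<\varphi(t)\le Ct^{a-1}e^{-t\min c_j}$. So $K$ is the convolution with a positive, radial, strictly decreasing function $k$. It lies in $L_r$ when $0\le1-1/r<2a/n$, and
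\begin{equation}\label{kdecay}
e^{\varepsilon|x|}(k+|\nabla k|)\in L_1(\rn)\text{ for some }\varepsilon>0.
\end{equation}

On the ball, the solution operator $G$ for $(-\Delta)^a$ is given by Boggio's formula, proved for all real $a>0$ in \cite{DG17,AJS18}:
\begin{equation}\label{boggio}
G(x,y)=\kappa\int_0^{\theta(x,y)}\frac{z^{a-1}\,dz}{(z+|x-y|^2)^{n/2}},\qquad
\theta(x,y)=(1-|x|^2)_+(1-|y|^2)_+,
\end{equation}
where $\kappa=\Gamma(n/2)/(4^a\pi^{n/2}\Gamma(a)^2)$. Thus $G(x,y)$ is $O(|x-y|^{2a-n})$ if $n>2a$, and is $O(|x-y|^{-\varepsilon})$ for every $\varepsilon>0$ otherwise. We have $K=\sum_{j\ge0}\lambda^jG^{j+1}$. Since a fixed power of $G$ maps $L_1$ to $L_2$ and $L_2$ to $L_\infty$, the kernel of $G^j$ is uniformly $O(\lambda_1^{-j})$ for large $j$.

In all three cases, $K$ therefore has a strictly positive kernel, and
\begin{equation}\label{mapping}
K\colon L_r(\Omega)\to L_s(\Omega)\text{ is bounded when }0\le\tfrac1r-\tfrac1s<\tfrac{2a}n .
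\end{equation}
On the ball, the Hardy--Littlewood--Sobolev inequality also allows $\frac1r-\frac1s=\frac{2a}n$ with $1<r<s<\infty$.

On radial functions, $G$ is a product of two fractional integrals. Factorizations of this kind are classical in potential theory, cf.\ \cite{S66}; we give a short derivation.

\begin{lem}\label{lemfact}
If $g$ is radial, and is nonnegative or in $L_2(B)$, then for $0<|x|<1$,
\begin{gather}\label{fact}
Gg(x)=\kappa\int_0^1(\tau-|x|^2)_+^{a-1}m_g(\tau)\,d\tau,\text{ where}\\
m_g(\tau)=\tau^{1-a-\frac n2}\int_B(\tau-|y|^2)_+^{a-1}g(y)\,dy=\int_B(1-|y|^2)^{a-1}g(\sqrt\tau\,y)\,dy.\nonumber
\end{gather}
\end{lem}

\begin{proof}
In \eqref{boggio}, substitute $z=(\tau-|x|^2)(\tau-|y|^2)/\tau$, where $\tau$ runs from $\max\{|x|^2,|y|^2\}$ to $1$. Let $\varrho=|x||y|/\tau$, and let $\omega$ be the angle between $x$ and $y$. Then $dz=(1-\varrho^2)\,d\tau$ and $z+|x-y|^2=\tau(1-2\varrho\cos\omega+\varrho^2)$, so
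\[
G(x,y)=\kappa\int_0^1\frac{(\tau-|x|^2)_+^{a-1}(\tau-|y|^2)_+^{a-1}}{\tau^{a-1+n/2}}\,
\frac{1-\varrho^2}{(1-2\varrho\cos\omega+\varrho^2)^{n/2}}\,d\tau .
\]
The last factor is the Poisson kernel of $B$. Its mean over the directions of $y$ is $1$.
\end{proof}

We note some consequences for radial $g$, using that $a\ge1$. If $g\ge0$, then $Gg$ and $Kg$ are nonincreasing. If $g\in C(\ol B)$, then $Gg\in C^1(\ol B)$, and if $g\in C^\infty(\ol B)$, then $Gg\in\mathcal E_a(\ol B)$. For $g\in L_2(B)$, the function $v=Gg$ has the boundary value
\begin{equation}\label{bv}
b(v)=\lim_{|x|\to1}v(x)/d(x)^a=2^aa^{-1}\kappa\, m_g(1).
\end{equation}
This depends continuously on $g\in L_2$, and it is positive if $g\ge0$, $g\not\equiv0$.

For the system \eqref{system} we assume that $p_1>1$ and $p_2\ge1$, interchanging the indices if necessary. We set $i'=3-i$ and
\[
\delta=1-\frac1{p_1+1}-\frac1{p_2+1}>0.
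\]
The exponents are \emph{subcritical} if $\delta<2a/n$ and \emph{critical} if $\delta=2a/n$. \emph{Throughout, they are assumed to be subcritical, except in case {\rm(C)}, where they may also be critical.} Then $K$ maps $L_{(p_i+1)/p_i}$ into $L_{p_{i'}+1}$.

A \emph{positive solution} of \eqref{system} is a pair of positive functions with
\begin{equation}\label{sol}
u_i\in L_{p_i+1}(\Omega)\cap L_\infty(\Omega),\qquad u_{i'}=Ku_i^{p_i},\qquad i=1,2.
\end{equation}
We then put $Q_i=u_i^{p_i-1}$. The following facts are proved in the Appendix. In the subcritical case, boundedness follows from the other conditions in \eqref{sol}. In case (A), $u_i$ and $\nabla u_i$ decay exponentially. Both $u_i$ are radial and nonincreasing, in case (A) after a common translation, which we always perform.

\section{Sign changes of radial functions}\label{sec3}

A radial function $g$ is said to be \emph{of type $(+,-)$} if there is an $r_0\in[0,\infty]$ such that $g\ge0$ for $r<r_0$ and $g\le0$ for $r>r_0$. Equivalently, there are no $r_1<r_2$ with $g(r_1)<0<g(r_2)$. The class is thus closed under pointwise limits. Our aim is to show that $K$ preserves it. For $G$ this comes from the factorization.

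\begin{lem}\label{lemG}
For $a\ge1$, $G$ preserves the bounded functions of type $(+,-)$.
\end{lem}

\begin{proof}
Let $g$ change sign at $r_0\in[0,1]$. Then $m_g(\tau)\ge0$ for $\tau\le r_0^2$. For $\tau>r_0^2$, $m_g(\tau)$ has the sign of
\[
\int_B\Bigl(\frac{\tau-|y|^2}{\tau-r_0^2}\Bigr)_+^{a-1}g(y)\,dy .
\]
The quotient decreases with $\tau$ when $|y|<r_0$, and increases when $|y|>r_0$, so the integral is nonincreasing in $\tau$. Hence there is a $\tau_0\in[0,1]$ such that $m_g\ge0$ for $\tau<\tau_0$ and $m_g\le0$ for $\tau>\tau_0$.

By \eqref{fact}, $Gg\le0$ for $r^2\ge\tau_0$. For $r^2<\tau_0$ it has the sign of
\[
\int_0^1\Bigl(\frac{\tau-r^2}{\tau_0-r^2}\Bigr)_+^{a-1}m_g(\tau)\,d\tau,
\]
which is nonincreasing in $r$ for the same reason.
\end{proof}

For the perturbed operators we argue with the quadratic form. The next lemma takes the place of the Wronskian in Sturm's theory. Note that multiplication by a function in $W^{2,\infty}(\rn)$ preserves $\dot H^a(\comega)$ for $0\le a\le2$, by interpolation.

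\begin{lem}\label{lemW}
Let $1\le a\le2$, $c\ge0$, $V\in L_\infty(\rn)$, and let $E$ be the bilinear form of $(c-\Delta)^a+V$ on $H^a(\rn)$. Fix $v\ge0$ in $H^a(\rn)$, and define the symmetric form
\[
\W(\psi_1,\psi_2)=E(v\psi_1,v\psi_2)-E(v,v\psi_1\psi_2),\qquad\psi_1,\psi_2\in W^{2,\infty}(\rn).
\]
Suppose that $\psi_1,\psi_2$ are radial, that $\psi_1$ is nondecreasing and $\psi_2$ nonincreasing, and that $\psi_1'\psi_2'=0$. Then $\W(\psi_1,\psi_2)\ge0$.
\end{lem}

\begin{proof}
We evaluate the expression $\W(\psi_1,\psi_2)$ for some simpler operators. Let $L=c-\Delta$. A multiplication operator gives $0$. The operator $L$ gives $\int v^2\nabla\psi_1\cdot\nabla\psi_2\,dx=0$, which settles the case $a=1$. For $\tau>0$, $(L+\tau)^{-1}$ has a positive convolution kernel $R_\tau$, and it gives
\[
-\tfrac12\iint R_\tau(x-y)v(x)v(y)\bigl(\psi_1(x)-\psi_1(y)\bigr)\bigl(\psi_2(x)-\psi_2(y)\bigr)\,dx\,dy\ge0 .
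\]
For $1<a<2$ the assertion now follows from the formula
\[
L^a=\frac{\sin\pi(a-1)}\pi\int_0^\infty\bigl(L-\tau+\tau^2(L+\tau)^{-1}\bigr)\tau^{a-2}\,d\tau .
\]
The bracket equals $L^2(L+\tau)^{-1}$, so the integral converges absolutely in the sense of forms on $H^a$. The case $a=2$ is obtained by letting $a\uparrow2$.
\end{proof}

We can now treat all three cases.

\begin{thm}\label{thmsign}
$K$ preserves the bounded functions of type $(+,-)$. Consequently, if $f>0$ and $\psi$ are radial, $f$ and $f\psi$ are bounded, and $\psi$ is monotone, then $K(f\psi)/Kf$ is monotone in the same direction as $\psi$.
\end{thm}

\begin{proof}
For nonincreasing $\psi$, the second assertion follows by applying the first to $f(\psi-t)$ for all $t\in\mathbb R$; for nondecreasing $\psi$ one changes the sign. In case (B), the first assertion is Lemma \ref{lemG}. In the other two cases we begin with some reductions.

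In case (A), $K$ is a product of operators $(c-\Delta)^{-a}$ with $c>0$ and $1\le a\le2$, so it suffices to consider one such factor. In case (C) we may replace $\lambda$ by $\lambda\chi$, where $\chi\in C_0^\infty(B)$ is radial and $0\le\chi\le1$. Indeed, the kernel of the solution operator $\sum_j(\lambda G\chi)^jG$ increases to that of $K$ as $\chi\uparrow1$. We keep the name $K$ for the modified operator, and let $E$ be the associated form. It is of the kind considered in Lemma \ref{lemW}, and is positive definite on $\dot H^a(\comega)$.

By dominated convergence, it is enough to consider $g=g_+-g_-$, where $g_\pm\ge0$ are smooth, radial and not identically zero, with
\[
\supp g_+\subset\{|x|<r_0\},\qquad \supp g_-\subset\Omega\cap\{|x|>r_0\}.
\]
In case (A) we can also assume that $g_-$ is a positive multiple of $|x|^{-n}$ for large $|x|$. Let $v_\pm=Kg_\pm$. We shall show that $\rho=v_+/v_-$ is nonincreasing in $\Omega$. Then $Kg=(\rho-1)v_-$ is of type $(+,-)$.

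In case (A), $v_+$ is a Schwartz function, while $v_-$ has bounded derivatives and $v_-\ge C^{-1}\ang x^{-n}$. So $\rho$ is a Schwartz function. In case (C), $v_\pm$ are smooth in $B$ by interior ellipticity, and hence $v_\pm=G(\lambda\chi v_\pm+g_\pm)\in\mathcal E_a(\ol B)$, with $b(v_-)>0$. So $\rho\in C^\infty(\ol B)$, and we extend it to a radial Schwartz function. In either case, set
\[
\psi_1(r)=\int_0^r\max\{\rho'(s),0\}\,ds,\qquad\psi_2=\rho-\psi_1 .
\]
These functions lie in $W^{2,\infty}(\rn)$, since $|\rho'(r)|\le Cr$, and they satisfy the hypotheses of Lemma \ref{lemW}.

Define $\W$ with $v=v_-$. Since $\rho v_-=v_+$ and $(g_+,v_-)=(g_-,v_+)$,
\[
\W(\rho,\psi_1)=\int(g_+v_--g_-v_+)\bigl(\psi_1-\psi_1(r_0)\bigr)\,dx\le0 .
\]
By Lemma \ref{lemW}, it follows that $\W(\psi_1,\psi_1)\le0$. On the other hand, put $h=v_-\psi_1-K(g_-\psi_1)$. Expanding $E(h,h)$ and using $v_-=Kg_-$, we find
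\[
\W(\psi_1,\psi_1)=E(h,h)+\tfrac12\iint K(x,y)g_-(x)g_-(y)\bigl(\psi_1(x)-\psi_1(y)\bigr)^2\,dx\,dy .
\]
So both terms on the right vanish. Thus $\psi_1$ equals a constant $t$ where $g_->0$, and $v_-\psi_1=K(g_-\psi_1)=tv_-$. Hence $\psi_1$ is constant in $\Omega$, which means that $\rho'\le0$ there.
\end{proof}

\section{Green's formula and the second radial eigenvalue}\label{sec4}

Let $Z=x\cdot\nabla$, and let $Y$ be the space of radial functions $g$ with $\ang xg\in L_2(\Omega)$. For $v=Kg$ and $\tilde v=K\tilde g$ with $g,\tilde g\in Y$, we define
\begin{equation}\label{defN}
N(v,\tilde v)=\begin{cases}(Sg,\tilde v)=(Sv,\tilde g)&\text{in case (A)},\\
\Gamma(a+1)^2|\partial B|\,b(v)b(\tilde v)-2a\lambda(v,\tilde v)&\text{on the ball}.\end{cases}
\end{equation}
Here $S=\sum_j2a_jc_j(c_j-\Delta)^{-1}$; it is the convolution with a positive radial function $s\in L_1(\rn)$.

\begin{lem}\label{lempoh}
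With this notation,
\begin{equation}\label{poh}
(g,Z\tilde v)+(\tilde g,Zv)+(n-2a)(g,\tilde v)=-N(v,\tilde v).
\end{equation}
\end{lem}

\begin{proof}
Both sides are continuous in $g,\tilde g\in Y$. In case (A) this follows from \eqref{kdecay}, and on the ball from \eqref{bv} and the inclusion $\dot H^a(\ol B)\subset\dot H^1(\ol B)$.

In case (A) we can therefore assume that $g,\tilde g$ are Schwartz functions. By Fourier transformation, $PZv=Zg+2ag-Sg$. Pairing with $\tilde v$ and using $Z^*=-Z-n$, we get \eqref{poh}.

On the ball, first let $\lambda=0$ and $g,\tilde g\in C^\infty(\ol B)$. Then $Zv\in\mathcal E_{a-1}(\ol B)$, and $(-\Delta)^aZv=Zg+2ag$ in $B$. The traces are
\[
\gamma_0^{a-1}Zv=-\Gamma(a+1)b(v),\quad\gamma_0^{a-1}\tilde v=0,\quad\gamma_1^{a-1}\tilde v=\Gamma(a+1)b(\tilde v).
\]
Green's formula \eqref{green} for $Zv$ and $\tilde v$ gives
\[
(Zg+2ag,\tilde v)-(Zv,\tilde g)=\Gamma(a+1)^2|\partial B|\,b(v)b(\tilde v),
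\]
which is \eqref{poh}. (One can also obtain it, for every $n\ge1$, by an integration by parts in $(Gg,\tilde g)=\kappa\int_0^1\tau^{a-1+n/2}m_gm_{\tilde g}\,d\tau$, using $m_{Zg}=2\tau m_g'$.)

For $\lambda>0$ we apply the result to $v=G(g+\lambda v)$ and $\tilde v=G(\tilde g+\lambda\tilde v)$, and use that $(v,Z\tilde v)+(\tilde v,Zv)=-n(v,\tilde v)$.
\end{proof}

Now fix an arbitrary positive solution $(u_1,u_2)$. The measures $d\pi_i=u_i^{p_i+1}dx$ have the same mass $M=(Ku_1^{p_1},u_2^{p_2})$. Formula \eqref{poh} for $u_1$ and $u_2$ is the Pohozaev identity
\begin{equation}\label{poh2}
N(u_1,u_2)=(2a-n\delta)M\ge0 .
\end{equation}
On radial functions, define
\[
T_i\colon L_2(\pi_i)\to L_2(\pi_{i'}),\qquad T_i\psi=K(u_i^{p_i}\psi)/u_{i'} .
\]
These operators have positive kernels, and $T_i1=1$, $T_2=T_1^*$. So they are contractions, by the Cauchy--Schwarz inequality. Moreover, $T_1$ is unitarily equivalent to $Q_2^{1/2}KQ_1^{1/2}$ on the radial functions in $L_2(\Omega)$. It is therefore injective and compact; in case (A) we use here that $Q_1\to0$ at infinity.

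Let $H_i$ be the space of radial functions in $L_2(\pi_i)$ with mean zero. Then $T_iH_i\subset H_{i'}$, and we set
\[
\sigma=\|T_1\|_{H_1\to H_2}\in\,]0,1].
\]
(When $p_1=p_2=p$ and $u_1=u_2=u$, the number $1/\sigma$ is the second radial eigenvalue $\mu$ of $Pw=\mu u^{p-1}w$.) The main estimate of the paper is the following.

\begin{thm}\label{thmgap}
For every positive solution, $p_1p_2\sigma^2<1$.
\end{thm}

\begin{proof}
\emph{Monotone eigenfunctions.} The bounded nonincreasing functions in $H_1$ span a dense subspace. Choose one of them, $\psi$, whose projection $\rho_1$ onto the eigenspace of $T_2T_1|_{H_1}$ for the eigenvalue $\sigma^2$ is nonzero. Then
\[
\rho_1=\lim_{j\to\infty}\sigma^{-2j}(T_2T_1)^j\psi .
\]
By Theorem \ref{thmsign}, the $T_i$ preserve bounded nonincreasing functions. So $\rho_1$ and $\rho_2=\sigma^{-1}T_1\rho_1$ are nonincreasing. They are nonconstant, have mean zero, and satisfy $T_i\rho_i=\sigma\rho_{i'}$. For $w_i=\rho_iu_i$, this says that
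\begin{equation}\label{eig}
w_{i'}=\sigma^{-1}K(Q_iw_i),\qquad(u_i^{p_i},w_i)=0 .
\end{equation}
Since $Q_1^{1/2}w_1\in L_2$ and $\ang xQ_1^{1/2}$ is bounded, $Q_1w_1\in Y$. As $K$ preserves $Y$, the functions $w_2$, $Q_2w_2$ and $w_1$ are in $Y$ as well.

\emph{Application of Green's formula.} Put $I_i=(Q_iw_i,Zu_i)$ and $F_i=u_i^{p_i+1}/(p_i+1)$. Since $(\rho_i,F_i)=0$, and $r^nF_i$ vanishes at both ends of the $r$-interval,
\begin{equation}\label{Ipos}
I_i=\int_\Omega\rho_i\operatorname{div}(xF_i)\,dx=|\partial B|\int r^nF_i\,d(-\rho_i)>0 .
\end{equation}
The integration by parts is justified by truncating $\rho_i$ at the levels $\pm j$ and letting $j\to\infty$.

Use \eqref{poh} with $v=u_{i'}$ and $\tilde v=w_i$, so that $g=u_i^{p_i}$ and $\tilde g=\sigma^{-1}Q_{i'}w_{i'}$. By \eqref{eig}, $(g,\tilde v)=0$ and $(g,Z\tilde v)=-(Zg,\tilde v)=-p_iI_i$. Hence
\begin{equation}\label{key}
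\sigma^{-1}I_{i'}-p_iI_i=-N_i,\qquad\text{where }N_i=N(u_{i'},w_i).
\end{equation}
We claim that $N_1,N_2<0$. Then $I_2>\sigma p_1I_1$ and $I_1>\sigma p_2I_2$, and the theorem follows in view of \eqref{Ipos}.

\emph{The sign of $N_i$ on the ball.} By \eqref{bv}, $\rho_i$ has the finite boundary value $\rho_i(1)=b(w_i)/b(u_i)$. This is the infimum of $\rho_i$, so it is negative. From \eqref{defN},
\[
N_i=\rho_i(1)N(u_1,u_2)-2a\lambda\int_Bu_1u_2\bigl(\rho_i-\rho_i(1)\bigr)\,dx .
\]
By \eqref{poh2}, both terms are $\le0$. The first is negative in the subcritical case, and the second is negative when $\lambda>0$.

\emph{The sign of $N_i$ in case {\rm(A)}.} The two expressions in \eqref{defN} give
\[
N_i=(S(Q_iu_i),w_i),\qquad\sigma N_{i'}=(Q_iSu_i,w_i).
\]
Their difference $C_i=N_i-\sigma N_{i'}$ thus involves only the commutator of $S$ and $Q_i$. After symmetrization in $x$ and $y$,
\[
C_i=-\tfrac12\iint s(x-y)u_i(x)u_i(y)\bigl(\rho_i(x)-\rho_i(y)\bigr)\bigl(Q_i(x)-Q_i(y)\bigr)\,dx\,dy .
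\]
Since $\rho_i$ and $Q_i$ are nonincreasing, $C_i\le0$. Moreover $C_1<0$, since neither $\rho_1$ nor $Q_1$ is constant. It follows that
\[
(1-\sigma^2)N_i=C_i+\sigma C_{i'}<0,\qquad i=1,2.
\]
As $\sigma\le1$, we conclude that $N_i<0$.
\end{proof}

\section{Uniqueness for the fractional Laplacian and its perturbations}\label{sec5}

To pass from Theorem \ref{thmgap} to uniqueness, we view the solutions as fixed points. Let $X$ be the space of radial functions in $L_{p_1+1}(\Omega)$, with norm $\|\cdot\|$. Powers of sign-changing functions are understood as $v^p=|v|^{p-1}v$. Set
\[
\Phi(v)=K\bigl((Kv^{p_1})^{p_2}\bigr),\qquad\T v=\Phi(v)/\|\Phi(v)\| .
\]
The map $\Phi\colon X\to X$ is $C^1$ and homogeneous of degree $p_1p_2>1$, and $\T$ is $C^1$ on $X\setminus\{0\}$.

Let $\CC$ be the set of nonnegative, nonincreasing $v\in X$ with $\|v\|=1$. It is closed and connected. It is mapped into itself by $\T$, since $K$ preserves nonnegative nonincreasing functions. If $(u_1,u_2)$ is a positive solution, then $u_1/\|u_1\|\in\CC$ is a fixed point of $\T$. Conversely, a fixed point $v\in\CC$ has exactly one positive multiple $u_1$ with $\Phi(u_1)=u_1$, and $(u_1,Ku_1^{p_1})$ is a positive solution provided that $v$ is bounded. In the subcritical case, $v$ is always bounded, by Lemma \ref{lemreg}.

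\begin{lem}\label{lemdyn}
{\rm(i)} Every bounded fixed point $v_*\in\CC$ has a neighborhood in $X$ on which $\T^jv\to v_*$.

{\rm(ii)} For $v\in\CC$, every limit point in $X$ of the sequence $\T^jv$ is a fixed point.
\end{lem}

\begin{proof}
(i) Write $v_*=u_1/\|u_1\|$. By homogeneity, $\T'(v_*)=\Pi\,\Phi'(u_1)$, where
\[
\Pi h=h-M^{-1}(u_1^{p_1},h)u_1,\qquad\Phi'(u_1)h=p_1p_2K\bigl(Q_2K(Q_1h)\bigr).
\]
Under the substitution $h=u_1\psi$, the space $H$ of radial functions in $L_2(Q_1dx)$ corresponds to the radial functions in $L_2(\pi_1)$. Then $\Pi$ corresponds to the orthogonal projection onto $H_1$, and $\Phi'(u_1)$ to $p_1p_2T_2T_1$. So $\T'(v_*)$ has norm $p_1p_2\sigma^2$ on $H$.

By H\"older's inequality, $X\subset H$ continuously, and $h\mapsto Q_1h$ is bounded from $H$ to $L_{(p_1+1)/p_1}$. Thus $\T'(v_*)$ is bounded from $H$ to $X$, and
\[
\|\T'(v_*)^{j+1}\|_{X\to X}\le C(p_1p_2\sigma^2)^j .
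\]
This tends to $0$ by Theorem \ref{thmgap}. Hence some power of $\T$ is a contraction on a small ball around $v_*$, which implies (i).

(ii) Put $\mathcal J(v)=\|Kv^{p_1}\|_{L_{p_2+1}}$ and $\tilde v=Kv^{p_1}/\mathcal J(v)$, so that $\T v=K\tilde v^{p_2}/\|K\tilde v^{p_2}\|$. The symmetry of $K$ and H\"older's inequality give
\begin{equation}\label{lyap}
\mathcal J(v)=(v^{p_1},K\tilde v^{p_2})\le\|K\tilde v^{p_2}\|=\bigl(K(\T v)^{p_1},\tilde v^{p_2}\bigr)\le\mathcal J(\T v).
\end{equation}
The first inequality is strict unless $\T v=v$. A limit point $v_*$ of the sequence lies in $\CC$ and satisfies $\mathcal J(v_*)=\lim_j\mathcal J(\T^jv)=\mathcal J(\T v_*)$. So it is a fixed point.
\end{proof}

\begin{thm}\label{thmuniq}
Let $n\ge1$, let $P$ be as in {\rm(A)}, {\rm(B)} or {\rm(C)}, and let $p_1,p_2\ge1$ with $p_1p_2>1$. If
\begin{equation}\label{subcrit}
\frac1{p_1+1}+\frac1{p_2+1}>1-\frac{2a}n,
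\end{equation}
then \eqref{system} has exactly one positive solution, up to translation in case {\rm(A)}. Moreover, $\T^jv\to u_1/\|u_1\|$ for every $v\in\CC$.

In case {\rm(C)}, there is at most one positive solution also when equality holds in \eqref{subcrit}.
\end{thm}

\begin{proof}
Let $\CC'\subset\CC$ be nonempty, closed, connected and invariant under $\T$. Suppose that the orbits in $\CC'$ are relatively compact, and that the fixed points in $\CC'$ are bounded functions. By Lemma \ref{lemdyn}, each orbit has a fixed point as a limit point, and then converges to it. The basins of attraction of the fixed points are relatively open, by Lemma \ref{lemdyn}(i) and the continuity of $\T$. They are disjoint and cover $\CC'$. Hence $\CC'$ contains exactly one fixed point, and it attracts all of $\CC'$.

In the subcritical case we can take $\CC'=\CC$; only the compactness of the orbits remains to be checked. By \eqref{lyap}, the normalizing factors $\|K\tilde v^{p_2}\|$ are bounded below along an orbit, while $\tilde v^{p_2}$ has norm $1$ in $L_{(p_2+1)/p_2}$. Since $0<\delta<2a/n$, \eqref{mapping} shows that $(\T^jv)_{j\ge1}$ is bounded in $L_{r_-}\cap L_{r_+}$ for some $r_-<p_1+1<r_+$. These functions are nonincreasing, so they are dominated by
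\[
C\min\{|x|^{-n/r_-},|x|^{-n/r_+}\}\in L_{p_1+1}.
\]
Helly's selection theorem and dominated convergence give the compactness.

In the critical case, let $u=(u_1,u_2)$ be a positive solution on $B$, and take for $\CC'$ the set
\[
\CC_u=\{v\in\CC\mid v/u_1\text{ is nondecreasing}\}.
\]
It is closed and connected, being the set of unit vectors in a closed convex cone of nonnegative functions. Any $v\in\CC_u$ satisfies $v\ge(\sup v)u_1/u_1(0)$, so $\sup v\le u_1(0)/\|u_1\|$. Hence $\CC_u$ is compact, by Helly's theorem. If $v/u_1$ is nondecreasing, then so are $Kv^{p_1}/u_2$ and $\Phi(v)/u_1$, by Theorem \ref{thmsign}. Thus $\CC_u$ is invariant.

It follows that all orbits in $\CC_u$ converge to $u_1/\|u_1\|$. But the constant function of norm $1$ belongs to $\CC_u$ for \emph{every} positive solution $u$. So $u_1/\|u_1\|$ is the same for all of them, and this determines $u$.
\end{proof}

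\begin{thm}\label{thmnondeg}
Let $(u_1,u_2)$ be a positive solution as in Theorem {\rm\ref{thmuniq}}, and let $w_1,w_2\in\dot H^a(\comega)$ solve
\[
Pw_1=p_2u_2^{p_2-1}w_2,\quad Pw_2=p_1u_1^{p_1-1}w_1\quad\text{in }\Omega .
\]
On the ball, $w_1=w_2=0$. In case {\rm(A)}, $(w_1,w_2)$ is a linear combination of the pairs $(\partial_ju_1,\partial_ju_2)$, $j=1,\dots,n$.
\end{thm}

\begin{proof}
Put $V_i=p_iQ_i$, so that $w_{i'}=K(V_iw_i)$. In case (A), we subtract a combination of the stated pairs to make $w_1$ orthogonal to all $\partial_ju_1$. We must then show, in all cases, that $w_1=0$.

Let $e$ be a unit vector, $x_e=x\cdot e$, and $\Omega_+=\Omega\cap\{x_e>0\}$. Let $\bar x$ denote the reflection of $x$ in $\{x_e=0\}$. On functions that are odd under this reflection, $K$ acts as an operator $K_+$ on $\Omega_+$ with a strictly positive symmetric kernel. Indeed, $k(x-y)>k(x-\bar y)$ and $G(x,y)>G(x,\bar y)$ for $x,y\in\Omega_+$.

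The odd functions $\zeta_i=-e\cdot\nabla u_i$ are bounded, nonnegative on $\Omega_+$, and not identically zero. We claim that
\begin{equation}\label{odd}
\zeta_{i'}=K_+(V_i\zeta_i)+\eta_{i'}\text{ on }\Omega_+,
\end{equation}
where $\eta_{i'}=0$ in case (A), and $\eta_{i'}>0$ on the ball. In case (A) this follows by differentiation of \eqref{sol}. On the ball, write $u_{i'}(x)=\int G(x,x+z)f(x+z)\,dz$, where $f=\lambda u_{i'}+u_i^{p_i}$ is Lipschitz continuous on $\rn$. Differentiating with the help of \eqref{boggio}, we get $\zeta_{i'}=G(\lambda\zeta_{i'}+V_i\zeta_i)+\eta$, where
\[
\eta(x)=2\kappa\int_B\frac{\theta(x,y)^{a-1}\bigl(x_e(1-|y|^2)+y_e(1-|x|^2)\bigr)}{(\theta(x,y)+|x-y|^2)^{n/2}}\,f(y)\,dy .
\]
The function $\eta$ is odd and bounded, since the other terms are. Adding the contributions from $y$ and $\bar y$, we see that it is positive on $\Omega_+$. So \eqref{odd} holds with $\eta_{i'}=\sum_{j\ge0}\lambda^jG^j\eta$. In particular, $\zeta_i>0$ on $\Omega_+$ in all cases.

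The odd parts $h_i$ of $w_i$ satisfy $h_i=K_+(V_{i'}h_{i'})$. By \eqref{odd},
\[
\int_{\Omega_+}V_i\zeta_i|h_i|\le\int_{\Omega_+}V_i\zeta_i\,K_+(V_{i'}|h_{i'}|)=\int_{\Omega_+}V_{i'}(\zeta_{i'}-\eta_{i'})|h_{i'}| .
\]
Add these inequalities for $i=1,2$. On the ball we get $h_1=h_2=0$. In case (A) we get equality, so $h_1$ has constant sign on $\Omega_+$; since $(h_1,\zeta_1)=0$, again $h_1=0$.

As $e$ was arbitrary, $w_1$ is radial. Then $\psi=w_1/u_1\in L_2(\pi_1)$ satisfies $\psi=p_1p_2T_2T_1\psi$. The operator $p_1p_2T_2T_1$ equals $p_1p_2>1$ on the constants, and has norm $<1$ on $H_1$ by Theorem \ref{thmgap}. Hence $\psi=0$.
\end{proof}

For the scalar equation this gives:

\begin{cor}\label{corscalar}
Let $P$ be as in {\rm(A)}, {\rm(B)} or {\rm(C)}, and let $p>1$. If $(n-2a)p<n+2a$, then \eqref{scalar} has exactly one solution $u\in\dot H^a(\comega)$, up to translation in case {\rm(A)}. If $(n-2a)p=n+2a$ in case {\rm(C)}, it has at most one bounded solution in $\dot H^a(\ol B)$.

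The kernel of $P-pu^{p-1}$ in $\dot H^a(\comega)$ is zero on the ball, and is spanned by $\partial_1u,\dots,\partial_nu$ in case {\rm(A)}.
\end{cor}

\begin{proof}
Take $p_1=p_2=p$. A solution $u$ as in the statement lies in $L_{p+1}$ and satisfies $u=Ku^p$, so $(u,u)$ is a positive solution of \eqref{system}, cf.\ Lemma \ref{lemreg}. This gives the uniqueness. Conversely, if $(u_1,u_2)$ is the radial positive solution, then so is $(u_2,u_1)$. Hence $u_1=u_2$, which gives the existence. For the last assertion, apply Theorem \ref{thmnondeg} with $w_1=w_2$.
\end{proof}

\begin{cor}\label{corsob}
Let $p>1$ and $(n-2a)p<n+2a$, and let $C_*$ be the best constant in the Sobolev inequality $\|v\|_{L_{p+1}}^2\le C_*(Pv,v)$, $v\in\dot H^a(\comega)$. Every extremal is a multiple of the solution $u$ in Corollary {\rm\ref{corscalar}}, up to translation in case {\rm(A)}.
\end{cor}

\begin{proof}
A suitable multiple $v$ of the extremal satisfies $v=Kg$, with $g=|v|^{p-1}v$. Then
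\[
(Kg,g)/\|g\|^2_{L_{(p+1)/p}}=\|v\|_{L_{p+1}}^{1-p}=C_* .
\]
By duality, $C_*$ is the supremum of the quotient on the left. Since the kernel of $K$ is strictly positive, $g$ must have constant sign. So $v$ or $-v$ solves \eqref{scalar}.
\end{proof}

\begin{rem}
The restriction $a\le2$ in case (C) is used only in the proof of Theorem \ref{thmsign}. We do not know whether uniqueness holds for $(-\Delta)^a-\lambda$ on the ball for all $0<\lambda<\lambda_1$ when $a>2$. The method does not apply to $a<1$, where the monotonicity used in Lemma \ref{lemG} and the sign in Lemma \ref{lemW} are lost.
\end{rem}

\section{Appendix. Regularity and symmetry of positive solutions}\label{sec6}

We prove here the facts stated at the end of Section \ref{sec2}.

\begin{lem}\label{lemreg}
In the subcritical case, nonnegative functions $u_i\in L_{p_i+1}(\Omega)$ with $u_{i'}=Ku_i^{p_i}$ are bounded. In case {\rm(A)}, $u_i$ and $\nabla u_i$ decay exponentially.
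\end{lem}

\begin{proof}
Fix $\delta'\in\,]\delta,2a/n[\,$. Suppose that $u_i\in L_r$ with $\frac1r=\frac1{p_i+1}-t$, $t\ge0$. By \eqref{mapping}, $u_{i'}\in L_s$ with
\[
\tfrac1s=\max\bigl\{0,\ \tfrac1{p_{i'}+1}-p_it-(\delta'-\delta)\bigr\}.
\]
Starting from $t=0$, we reach $L_\infty$ in finitely many steps.

In case (A), the $u_i$ are then Lipschitz continuous by \eqref{kdecay}, so they tend to $0$ at infinity. We have $u_1=K(Q_2K(Q_1u_1))$, with $Q_2$ bounded and $Q_1\to0$. So for every $t>0$ there are $C,R$ such that
\[
u_1\le tK^2u_1+CK^21_{\{|x|<R\}} .
\]
The operator $K$ is bounded on $L_\infty$ and on $e^{-\varepsilon|x|}L_\infty$. Iterating the inequality for a small $t$, we get $u_1=O(e^{-\varepsilon|x|})$. The estimates for $u_2$ and $\nabla u_i$ follow from \eqref{kdecay}.
\end{proof}

The symmetry is obtained by the integral form of the moving plane method of Chen, Li and Ou \cite{CLO06}. We follow \cite{MC08} on $\rn$, and \cite{BGW08} on the ball.

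\begin{lem}\label{lemsym}
The components of a positive solution are radial and nonincreasing, in case {\rm(A)} after a common translation.
\end{lem}

\begin{proof}
In case (A), write $G(x,y)=k(x-y)$. Then in all cases $u_i=Gf_i$, with $f_i=\lambda u_i+u_{i'}^{p_{i'}}$. We have $G(x,y)\le k_0(x-y)$ for a radial $k_0\in L_1(\rn)$, and the $u_i$ are continuous on $\rn$.

Let $\Sigma_\mu=\{x_1>\mu\}$, and let $x^\mu$ be the reflection of $x$ in $\partial\Sigma_\mu$; on the ball we take $\mu\ge0$. For $x,y\in\Sigma_\mu$,
\begin{equation}\label{refl}
D_\mu(x,y):=G(x^\mu,y^\mu)-G(x,y^\mu)\ge\max\{0,\ G(x,y)-G(x^\mu,y)\},
\end{equation}
and $D_\mu(x,y)>0$ if $x,y^\mu\in\Omega$. This is clear in case (A). On the ball, both $\theta(x,y^\mu)$ and $\theta(x^\mu,y)$ lie between $\theta(x,y)$ and $\theta(x^\mu,y^\mu)\ge\theta(x,y)$, while
\[
|x-y|=|x^\mu-y^\mu|<|x-y^\mu|=|x^\mu-y| .
\]
By \eqref{boggio}, this gives the positivity of $D_\mu$. It also gives
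\[
G(x^\mu,y^\mu)-G(x,y)\ge|G(x,y^\mu)-G(x^\mu,y)|,
\]
since the left side is the integral of a larger function over a larger interval. So \eqref{refl} holds, and it implies
\begin{equation}\label{mp}
u_i(x^\mu)-u_i(x)\ge\int_{\Sigma_\mu}D_\mu(x,y)\bigl(f_i(y^\mu)-f_i(y)\bigr)\,dy,\qquad x\in\Sigma_\mu .
\end{equation}

Put $h_i(x)=(u_i(x)-u_i(x^\mu))_+$ on $\Sigma_\mu$ and $h_i=0$ elsewhere, and let $O_\mu=\{h_1+h_2>0\}$. From \eqref{mp},
\[
h_i\le k_0*(\lambda h_i+p_{i'}Q_{i'}h_{i'}).
\]
Taking supremum norms, we find on the ball and in case (A), respectively,
\begin{gather*}
\|h_1+h_2\|_\infty\le C\|k_0*1_{O_\mu}\|_\infty\|h_1+h_2\|_\infty,\\
\|h_1\|_\infty\le C\|h_2\|_\infty\le C'\|k_0*(Q_11_{O_\mu})\|_\infty\|h_1\|_\infty .
\end{gather*}
Recall that $Q_1\to0$ at infinity. Hence there are $R,\varepsilon_0>0$, independent of $\mu$, such that $O_\mu$ is empty whenever $O_\mu\cap\{|x|<R\}$ has measure less than $\varepsilon_0$. This applies for $\mu$ near $1$ on the ball, and for large $\mu$ in case (A).

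Let $\mu_0$ be the infimum of the admissible $\mu$ such that $O_{\mu'}$ is empty for all $\mu'\ge\mu$. In case (A) it is finite, since $u_1\to0$ at infinity. By continuity, $O_{\mu_0}$ is empty. If one of the $u_i$ is not symmetric about $\partial\Sigma_{\mu_0}$, then two applications of \eqref{mp} give $u_i(x^{\mu_0})>u_i(x)$ on $\Sigma_{\mu_0}\cap\Omega$ for both $i$. The measure of $O_\mu\cap\{|x|<R\}$ then tends to $0$ as $\mu\to\mu_0$. This contradicts the definition of $\mu_0$, unless $\Omega=B$ and $\mu_0=0$.

On the ball, symmetry about a plane with $\mu_0>0$ is impossible, so $\mu_0=0$. Since this holds for every direction, the lemma follows. In case (A), we find in every direction a common plane of symmetry of $u_1$ and $u_2$, away from which they are nonincreasing. All these planes pass through the center of mass of $u_1$, which we take as the origin.
\end{proof}

\begin{thebibliography}{BCSN18}

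\bibitem[AJS18]{AJS18} N. Abatangelo, S. Jarohs and A. Salda\~na, \emph{Green function and Martin kernel for higher-order fractional Laplacians in balls}, Nonlinear Anal. 175 (2018), 173--190.

\bibitem[A92]{A92} J. P. Albert, \emph{Positivity properties and stability of solitary-wave solutions of model equations for long waves}, Comm. Partial Differential Equations 17 (1992), 1--22.

\bibitem[AT92]{AT92} C. J. Amick and J. F. Toland, \emph{Homoclinic orbits in the dynamic phase-space analogy of an elastic strut}, European J. Appl. Math. 3 (1992), 97--114.

\bibitem[BGW08]{BGW08} E. Berchio, F. Gazzola and T. Weth, \emph{Radial symmetry of positive solutions to nonlinear polyharmonic Dirichlet problems}, J. Reine Angew. Math. 620 (2008), 165--183.

\bibitem[BCSN18]{BCSN18} D. Bonheure, J.-B. Casteras, E. Moreira dos Santos and R. Nascimento, \emph{Orbitally stable standing waves of a mixed dispersion nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. 50 (2018), 5027--5071.

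\bibitem[BST14]{BST14} D. Bonheure, E. Moreira dos Santos and H. Tavares, \emph{Hamiltonian elliptic systems: a guide to variational frameworks}, Port. Math. 71 (2014), 301--395.

\bibitem[B74]{B74} D. W. Boyd, \emph{The power method for $\ell^p$ norms}, Linear Algebra Appl. 9 (1974), 95--101.

\bibitem[BS00]{BS00} J. Busca and B. Sirakov, \emph{Symmetry results for semilinear elliptic systems in the whole space}, J. Differential Equations 163 (2000), 41--56.

\bibitem[BT90]{BT90} A. P. Buslaev and V. M. Tikhomirov, \emph{Spectra of nonlinear differential equations and widths of Sobolev classes}, Mat. Sb. 181 (1990), 1587--1606.

\bibitem[CLO06]{CLO06} W. Chen, C. Li and B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006), 330--343.

\bibitem[D99]{D99} R. Dalmasso, \emph{Existence and uniqueness results for polyharmonic equations}, Nonlinear Anal. 36 (1999), 131--137.

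\bibitem[D00]{D00} R. Dalmasso, \emph{Existence and uniqueness of positive solutions of semilinear elliptic systems}, Nonlinear Anal. 39 (2000), 559--568.

\bibitem[DIS26]{DIS26} F. De Marchis, I. Ianni and A. Salda\~na, \emph{Asymptotic analysis and uniqueness of positive solutions to slightly subcritical fractional problems in symmetric domains}, arXiv:2611.28503.

\bibitem[DG17]{DG17} S. Dipierro and H.-C. Grunau, \emph{Boggio's formula for fractional polyharmonic Dirichlet problems}, Ann. Mat. Pura Appl. 196 (2017), 1327--1344.

\bibitem[FW24]{FW24} M. M. Fall and T. Weth, \emph{Second radial eigenfunctions to a fractional Dirichlet problem and uniqueness for a semilinear equation}, arXiv:2405.02120.

\bibitem[FL13]{FL13} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$}, Acta Math. 210 (2013), 261--318.

\bibitem[FLS16]{FLS16} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016), 1671--1726.

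\bibitem[GGS10]{GGS10} F. Gazzola, H.-C. Grunau and G. Sweers, \emph{Polyharmonic Boundary Value Problems}, Lecture Notes in Math. 1991, Springer, 2010.

\bibitem[GNN79]{GNN79} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem[G15]{G15} G. Grubb, \emph{Fractional Laplacians on domains, a development of H\"ormander's theory of $\mu$-transmission pseudodifferential operators}, Adv. Math. 268 (2015), 478--528.

\bibitem[G18]{G18} G. Grubb, \emph{Green's formula and a Dirichlet-to-Neumann operator for fractional-order pseudodifferential operators}, Comm. Partial Differential Equations 43 (2018), 750--789.

\bibitem[G20]{G20} G. Grubb, \emph{Exact Green's formula for the fractional Laplacian and perturbations}, Math. Scand. 126 (2020), 568--592.

\bibitem[JZZ26]{JZZ26} Y. Jiang, X. Zeng and H.-S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\mathbb R$}, arXiv:2611.20376.

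\bibitem[K68]{K68} S. Karlin, \emph{Total Positivity}, Vol. I, Stanford University Press, 1968.

\bibitem[K89]{K89} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem[KL92]{KL92} M. K. Kwong and Y. Li, \emph{Uniqueness of radial solutions of semilinear elliptic equations}, Trans. Amer. Math. Soc. 333 (1992), 339--363.

\bibitem[MC08]{MC08} L. Ma and D. Chen, \emph{Radial symmetry and monotonicity for an integral equation}, J. Math. Anal. Appl. 342 (2008), 943--949.

\bibitem[PS90]{PS90} P. Pucci and J. Serrin, \emph{Critical exponents and critical dimensions for polyharmonic operators}, J. Math. Pures Appl. 69 (1990), 55--83.

\bibitem[RS14]{RS14} X. Ros-Oton and J. Serra, \emph{The Pohozaev identity for the fractional Laplacian}, Arch. Ration. Mech. Anal. 213 (2014), 587--628.

\bibitem[RS15]{RS15} X. Ros-Oton and J. Serra, \emph{Local integration by parts and Pohozaev identities for higher order fractional Laplacians}, Discrete Contin. Dyn. Syst. 35 (2015), 2131--2150.

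\bibitem[S66]{S66} I. N. Sneddon, \emph{Mixed Boundary Value Problems in Potential Theory}, North-Holland, 1966.

\bibitem[S93]{S93} P. N. Srikanth, \emph{Uniqueness of solutions of nonlinear Dirichlet problems}, Differential Integral Equations 6 (1993), 663--670.

\bibitem[Z92]{Z92} L. Zhang, \emph{Uniqueness of positive solutions of $\Delta u+u+u^p=0$ in a ball}, Comm. Partial Differential Equations 17 (1992), 1141--1164.

\end{thebibliography}

\end{document}
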